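\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Bp}{\mathbf B_+}
\newcommand{\rd}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Ex}{Ex}
\DeclareMathOperator{\lct}{lct}

\title[Foliated Grauert--Riemenschneider vanishing]{A Grauert--Riemenschneider theorem for foliations of arbitrary rank}
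\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f\colon (Y,\G)\to (X,\F)$ be a projective birational morphism between foliations with canonical singularities, with $Y$ of klt type and $X$ any normal variety. We compute $Rf_*\cO_Y(K_\G)$. The higher direct images vanish when $X$ is of klt type, which answers a question of Hacon and Langer for such morphisms in every dimension and rank. When $K_\F$ is Cartier, they vanish if and only if $X$ has rational singularities. The results hold equally for non-integrable distributions, and fail for log canonical foliations.
\end{abstract}

\maketitle

\section{Introduction}

The Grauert--Riemenschneider theorem makes the cohomology of the canonical sheaf a birational invariant. For foliations there is no general Kodaira-type vanishing theorem from which to deduce an analogue. Hacon and Langer \cite{HL} nevertheless proved one for foliated surfaces with canonical singularities, and Chen \cite{Chen} extended it to a class of log canonical surface singularities. These proofs are specific to dimension two. Hacon and Langer asked the following.

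\begin{question}[{\cite[Introduction]{HL}}]\label{q}
Let $f\colon (Y,\G)\to(X,\F)$ be a proper birational morphism of foliated varieties with canonical singularities. Is $R^if_*\cO_Y(K_\G)=0$ for all $i>0$?
\end{question}

In dimension at least three some hypothesis on the underlying varieties is needed (Example \ref{ex1}). We answer the question for projective morphisms under the hypothesis customary in the minimal model program.

\begin{theorem}[= Corollary \ref{gr}]\label{A}
Let $f\colon(Y,\G)\to(X,\F)$ be a projective birational morphism of foliated varieties with canonical singularities. If $X$ and $Y$ are of klt type, then $f_*\cO_Y(K_\G)=\cO_X(K_\F)$ and $R^if_*\cO_Y(K_\G)=0$ for all $i>0$.
\end{theorem}

Over an arbitrary normal base we can say exactly what the higher direct images are. They depend only on the Weil divisor $K_\F$.

\begin{theorem}[= Corollary \ref{formula}]\label{B}
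Let $f$ be as above, with $Y$ of klt type and $X$ only normal. For any log resolution $\pi\colon W\to X$,
\[
Rf_*\cO_Y(K_\G)\simeq R\pi_*\cO_W(\rd{\pi^*K_\F}).
\]
In particular, if $K_\F$ is Cartier, then Question \ref{q} has a positive answer for $f$ if and only if $X$ has rational singularities.
\end{theorem}

Both statements follow from Theorem \ref{main}, which allows a boundary. We use no resolution or classification of foliation singularities, no first integrals, and not even closure under the Lie bracket. Theorem \ref{A} becomes false if ``canonical'' is replaced by ``log canonical'', already on smooth threefolds (Example \ref{ex2}). Our method does not cover non-projective proper morphisms or varieties $Y$ that are not of klt type, and we always assume that foliated canonical divisors are $\Q$-Cartier.

The plan is to factor $f$, up to a crepant morphism, into $K_\G$-negative steps of the classical MMP, and to show that each step preserves the cohomology of $K_\G$. Realizing foliated steps as classical ones is a known technique. It is used for corank one foliations in \cite{CS21,CS26} and for algebraically integrable ones in \cite{ACSS,CD,LMX}, where the classical boundary comes from invariant divisors or from a fibration. We take the boundary instead from a linear series attached to the normal bundle, and control its singularities by the following estimate. Here $\sigma_P$ is the asymptotic order of vanishing along $P$, and $w_N(P)$ is the logarithmic order of $\alpha$ as an $N$-valued form (see Section \ref{prelim}).

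\begin{theorem}[= Theorem \ref{key}]\label{C}
Let $(Y,\Delta)$ be a $\Q$-factorial klt pair, projective and birational over a normal affine variety, with $K_Y+\Delta$ relatively nef. Let $\alpha\neq0$ be a rational $q$-form and $N$ a $\Q$-divisor with $N+\dv\alpha\geq0$. Then for every prime divisor $P$ over $Y$,
\[
\sigma_P(K_Y+\Delta+N)\leq w_N(P).
\]
\end{theorem}

To prove it we apply the Bochner formula to a metric with prescribed volume form, as Enoki \cite{En} and Guenancia \cite{Gu} do in their proofs of generic semipositivity. Our metric lies in a big class that need not be nef. The relevant equation was solved weakly in \cite{BEGZ}, with smoothness in the nef case. We need smoothness and polynomial bounds in general, and derive them from a Hermitian perturbation and Tsuji's barrier argument \cite{Ts}. A December 2026 preprint of Liu, \emph{Minimal models for foliations of arbitrary rank}, which we have not seen, may overlap with the auxiliary Proposition \ref{mmp}. We claim no priority for that proposition.

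As an application, in the situation of Theorem \ref{A} the morphism $f$ preserves the cohomology of the foliated canonical sheaf and of the conormal determinant (Corollary \ref{dual}).

\section{Preliminaries}\label{prelim}

We work over $\mathbb C$ and follow \cite{KM}. A normal variety $X$ is \emph{of klt type} if $(X,\Delta)$ is klt for some $\Delta\geq0$. Prime divisors over $X$ include those on $X$, and $A_X(P)$ denotes the log discrepancy.

\begin{definition}[Foliations]
A \emph{distribution} on a normal variety $X$ is a saturated subsheaf $\F\subset T_X$. It is a \emph{foliation} if it is closed under the Lie bracket. Everything below applies to distributions. If $\F$ has corank $q$, we fix a rational $q$-form $\alpha$ generating $\det(T_X/\F)^*$ at the generic point. It defines the induced distribution on every birational model, and
\[
K_\F=K_X-\dv\alpha .
\]
For a prime divisor $P$ over $X$, put $\epsilon(P)=0$ if $P$ is invariant, that is, generically tangent to the induced distribution. Otherwise put $\epsilon(P)=1$.
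\end{definition}

\begin{definition}[Singularities]
Let $B\geq0$ be a $\Q$-divisor with $K_\F+B$ $\Q$-Cartier. For $P$ on a model $\pi\colon W\to X$, let $a(P,\F,B)$ be its coefficient in $K_{\F_W}-\pi^*(K_\F+B)$. The pair $(\F,B)$ is \emph{lc} if $a(P,\F,B)\geq-\epsilon(P)$ for all $P$. We call it \emph{klt} if moreover $a(P,\F,B)>-1$ for all $P$ (compare \cite{LMX}). Finally, $\F$ is \emph{canonical} if $a(P,\F,0)\geq0$ for all $P$, in which case $(\F,0)$ is klt.
\end{definition}

\begin{definition}[Logarithmic order]
Let $\alpha\neq0$ be a rational $q$-form and $z$ a local parameter at the generic point of $P$. We write $\ord^{\log}_P\alpha$ for the largest $k$ such that $z^{-k}\alpha$ lies in $\Omega^q(\log P)$ there. For a $\Q$-Cartier $\Q$-divisor $N$ on $X$ with $N+\dv\alpha\geq0$, put
\[
w_N(P)=\ord^{\log}_P\alpha+\ord_PN .
\]
\end{definition}

Suppose that $\alpha$ defines $\F$. Then $P$ is invariant exactly when $z^{-k}\alpha$ has nonzero residue, and $\ord_P^{\log}\alpha=\ord_P\alpha+1-\epsilon(P)$. Hence, for $X$ $\Q$-factorial and $N=B-\dv\alpha$,
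\begin{equation}\label{disc}
K_\F+B=K_X+N,\qquad a(P,\F,B)+\epsilon(P)=A_X(P)-w_N(P).
\end{equation}

\begin{lemma}\label{ext}
Let $X$ be $\Q$-factorial and klt, let $\alpha$ define $\F$, and let $N+\dv\alpha\geq0$. Then $w_N(P)\geq0$ for all $P$, and $w_N(P)>0$ if $P$ is invariant.
\end{lemma}

\begin{proof}
We may assume $N=-\dv\alpha$. Work near the generic point of the centre of $P$, and let $\nu\colon\tilde X\to X$ be the index one cover of $N$. It is \'etale in codimension one, so $\tilde X$ is klt. Write $\nu^*N=\dv h$. The reflexive form $h\nu^*\alpha$ is regular on every resolution of $\tilde X$, by \cite[Theorem 1.4]{GKKP}. Let $\tilde P$ lie over $P$ with ramification index $e$. At the generic points, $\Omega^q(\log P)$ pulls back isomorphically to $\Omega^q(\log\tilde P)$, and residues are multiplied by $e$. Thus $e\,w_N(P)=\ord^{\log}_{\tilde P}(h\nu^*\alpha)\geq0$. A regular form has zero residue, so equality forces $P$ to be non-invariant.
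\end{proof}

Call $(V,D)$ \emph{admissible} if either $V$ is of klt type and $D$ is a $\Q$-Cartier Weil divisor, or $V$ is smooth and $D$ is a $\Q$-divisor whose fractional part has snc support.

\begin{lemma}\label{rat}
Let $h\colon V'\to V$ be proper and birational. If $(V,D)$ and $(V',h^*D)$ are admissible, then $Rh_*\cO_{V'}(\rd{h^*D})=\cO_V(\rd D)$.
\end{lemma}

\begin{proof}
Locally $mD=\dv u$ for some $m>0$. Normalize $V$ and $V'$ in $\mathbb C(V)[x]/(x^m-u)$. Each cover is either \'etale in codimension one over a variety of klt type, or branched along an snc divisor of a smooth variety. So both have rational singularities, and the induced map $\tilde h$ satisfies $R\tilde h_*\cO=\cO$. Now take the eigensheaves for the character of $x$.
\end{proof}

\begin{definition}[Asymptotic order]
For a $\Q$-Cartier $\Q$-divisor $L$ on a normal variety, put
\[
\sigma_P(L)=\inf\{\ord_PL' : 0\leq L'\sim_\Q L\}.
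\]
This is homogeneous and subadditive in $L$. It is always finite on a variety that has a birational morphism to an affine one.
\end{definition}

Let $L$ be a big $\Q$-divisor on a smooth projective $n$-fold $W$. We write $\Bp(L)$ for its augmented base locus and $\langle L^k\rangle$ for its positive products. We use three facts about them.
\begin{enumerate}
\item[(P1)] Every closed positive current in $c_1(L)$ has generic Lelong number at least $\sigma_P(L)$ along a prime divisor $P\subset W$ \cite{Bou}.
\item[(P2)] Let $\omega_0$ be a K\"ahler form. Consider closed positive currents $T\in c_1(L)$ whose potentials are locally bounded on a dense Zariski open set. The non-pluripolar mass $\int\langle T^k\rangle\wedge\omega_0^{n-k}$ does not decrease when $T$ becomes less singular. Its supremum is $\langle L^k\rangle\cdot[\omega_0]^{n-k}$, and is approached by K\"ahler currents with analytic singularities \cite[Theorem 1.16, Proposition 1.18]{BEGZ}.
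\item[(P3)] We have $\vol(L)=\langle L^n\rangle=\langle L^{n-1}\rangle\cdot L$, and $\langle L^{n-1}\rangle\cdot P=0$ for every prime divisor $P\subset\Bp(L)$ \cite[Corollary 3.6, Theorems B and C]{BFJ}.
\end{enumerate}

\section{Base loci and twisted forms}

\subsection{A Monge--Amp\`ere equation}\label{setting}
In this subsection and the next, $W$ is a smooth projective $n$-fold, $D=\sum D_i$ is an snc divisor, and $b_i<1$ are rational numbers. We are given a $\Q$-divisor
\[
L\sim_\Q A_0+\sum a_iD_i,\qquad A_0\text{ ample},\quad a_i\geq0 .
\]
Let $E$ be the sum of the $D_i$ with $a_i>0$. We assume that
\begin{equation}\label{hyp}
E\subset\Bp(L),\qquad b_i\geq0\ \text{ whenever }a_i=0 .
\end{equation}

Put $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$ and $\Delta_g=\tr_gdd^c$. Fix a smooth closed form $\theta\in c_1(L)$, a K\"ahler form $\omega_0\in c_1(A_0)$, a smooth volume form $dV$, and $t\in(0,1]$. Let $s_i$ be a section defining $D_i$, with a Hermitian metric of curvature $\Theta_i$ such that $|s_i|\leq1$. For a reduced divisor $Z\leq D$ put $|s_Z|=\prod_{D_i\subset Z}|s_i|$.

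By a \emph{barrier} we mean a function $\rho'$ with analytic singularities, smooth off its poles, such that $\theta+dd^c\rho'$ is a K\"ahler current. For a suitable smooth $\rho_0$, the function
\[
\rho=\rho_0+\sum a_i\log|s_i|^2
\]
is a barrier with $\theta+dd^c\rho=\omega_0$ off $E$.

Choose $\beta\in(0,1)$ with $b_i\leq1-\beta$ for all $i$. For $\delta=(\delta_i)$ with $0\leq\delta_i\leq1$, put
\[
\mu_\delta=\prod(|s_i|^2+\delta_i)^{-b_i}\,dV,\qquad \kappa_\delta=\sum(|s_i|^2+\delta_i)^\beta .
\]
Direct differentiation gives
\begin{align}
dd^c\log(|s_i|^2+\delta_i)&\geq-\Theta_i+\frac{\delta_i}{|s_i|^2+\delta_i}\Theta_i,\label{log}\\
dd^c(|s_i|^2+\delta_i)^\beta&\geq\beta^2(|s_i|^2+\delta_i)^{\beta-1}\tfrac{\sqrt{-1}}{2\pi}\langle\nabla s_i,\nabla s_i\rangle-C\omega_0.\notag
\end{align}
Since $D$ is snc, for every K\"ahler form $\omega$ there are therefore $\eta,c>0$, independent of $\delta$, such that
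\begin{equation}\label{cone}
\omega+\eta\,dd^c\kappa_\delta>0,\qquad(\omega+\eta\,dd^c\kappa_\delta)^n\geq c\,\mu_\delta
\end{equation}
wherever $\kappa_\delta$ is smooth. For $\tau\in[0,1]$ we write $\mu_\tau,\kappa_\tau$ for the case in which $\delta_i=0$ for $D_i\subset E$ and $\delta_i=\tau$ otherwise.

\begin{proposition}\label{ma}
For $\tau\in(0,1]$ there is a $\theta$-psh function $\varphi_\tau$, smooth off $E$, such that $g_\tau=\theta+dd^c\varphi_\tau$ is K\"ahler off $E$ and satisfies
\[
g_\tau^n=e^{t\varphi_\tau}\mu_\tau .
\]
Moreover:
\begin{enumerate}
\item for each barrier $\rho'$ we have $\rho'-C\leq\varphi_\tau\leq C$, with $C$ independent of $\tau$;
\item $\tr_{g_\tau}\omega_0\leq C|s_E|^{-C}$, with $C$ depending on $\tau$;
\item along some sequence $\tau\to0$, the $\varphi_\tau$ converge in $C^\infty_{\rm loc}(W\setminus D)$ to a $\theta$-psh function $\varphi_0$, and $g_0=\theta+dd^c\varphi_0$ is K\"ahler off $D$.
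\end{enumerate}
\end{proposition}

\begin{proof}
Take all $\delta_i>0$ and put
\[
\lambda=C_1\sum_{D_i\subset E}\frac{\delta_i}{|s_i|^2+\delta_i}.
\]
By \eqref{log}, for a fixed large $C_1$,
\[
\theta+\lambda\omega_0+dd^c\Big(\rho_0+\sum a_i\log(|s_i|^2+\delta_i)\Big)\geq\omega_0 .
\]
The left side is a Hermitian metric $\chi$, in general not closed. By Cherrier's theorem \cite{Che}, the equation $(\chi+dd^cu)^n=e^{tu+F}\chi^n$ on a compact Hermitian manifold has a smooth solution with $\chi+dd^cu>0$, for every smooth $F$. Thus there is a smooth $\varphi$ with
\[
g:=\theta+\lambda\omega_0+dd^c\varphi>0,\qquad g^n=e^{t\varphi}\mu_\delta .
\]

\emph{Step 1: bounds on $\varphi$.} We have $0<g\leq C\omega_0+dd^c\varphi$. So $\varphi$ is $C\omega_0$-psh and $\int e^{t\varphi}\mu_\delta\leq C$. Jensen's inequality bounds from above the mean of $\varphi$ on a fixed ball away from $D$. Compactness of normalized $C\omega_0$-psh functions then gives $\varphi\leq C$.

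Let $\rho'$ be a barrier with $\theta+dd^c\rho'\geq\omega$, and take $\eta$ as in \eqref{cone}. The function $\varphi-\rho'-\eta\kappa_\delta$ attains its minimum off the poles of $\rho'$. At that point $g^n\geq c\mu_\delta$, so $\varphi\geq-C$ there. As $\rho'$ is bounded above and $\kappa_\delta$ is bounded, $\varphi\geq\rho'-C$ everywhere. These constants do not depend on $\delta$.

\emph{Step 2: the Laplacian estimate.} We treat two cases together. In the first, $Z=D$ and constants are independent of $\delta$. In the second, $Z=E$, we have $\delta_i=\tau$ for $D_i\not\subset E$, and constants may depend on $\tau$. Write $\mu_\delta=e^F\omega_0^n$. In both cases
\begin{equation}\label{data}
C^{-1}|s_Z|^C\leq e^F\leq C|s_Z|^{-2},\qquad |dd^cF|_{\omega_0}+|dd^c\lambda|_{\omega_0}\leq C|s_Z|^{-2}.
\end{equation}

Put $S=\tr_{\omega_0}g$ and $S'=\tr_g\omega_0$. At a given point take normal coordinates for $\omega_0$ in which $g$ is diagonal, and let
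\[
\Lambda=\sum_{i,j,k}g^{i\bar i}g^{j\bar j}|\partial_kg_{i\bar j}|^2 .
\]
The form $g-\lambda\omega_0$ is closed. Hence at that point
\begin{gather*}
\partial_i\partial_{\bar i}g_{k\bar k}-\partial_k\partial_{\bar k}g_{i\bar i}=O(|s_Z|^{-2}),\\
\partial_iS=\sum_k\partial_kg_{i\bar k}+(n-1)\partial_i\lambda .
\end{gather*}
Apply $\Delta_{\omega_0}$ to the logarithm of the equation. The first identity, \eqref{data} and $\Delta_{\omega_0}\varphi\geq-C$ give
\[
\Delta_gS\geq\Lambda-CSS'-C|s_Z|^{-2}(1+S').
\]
Let $\tilde S=S-(n-1)\lambda+C_2$, with $C_2$ chosen so that $\tilde S\geq S+1$. It satisfies the same inequality with a larger $C$. The second identity and the Cauchy--Schwarz inequality give $|\partial\tilde S|_g^2\leq S\Lambda\leq\tilde S\Lambda$. Therefore
\begin{equation}\label{ay}
\Delta_g\log\tilde S\geq-C_3(1+S')\qquad\text{wherever }\tilde S\geq|s_Z|^{-2}.
\end{equation}

Choose $\eta'>0$ so that $\rho_Z=\rho+\eta'\log|s_Z|^2$ satisfies $\theta+dd^c\rho_Z\geq\omega_0/2$. Off $Z$ we then have $\Delta_g(\varphi-\rho_Z)\leq n-S'/2$. Take $M\geq\max(2C_3+2,1/\eta')$. The function
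\[
G=\log\tilde S-M(\varphi-\rho_Z)
\]
attains its maximum at a point $x\notin Z$.

We claim that $\tilde S\leq C|s_Z|^{-2}$ at $x$. We may assume that \eqref{ay} applies there, and then $\Delta_gG\leq0$ gives $S'(x)\leq C$. So $S\leq C(S')^{n-1}e^{t\varphi+F}\leq C|s_Z|^{-2}$ at $x$, as claimed.

By Step 1, $\varphi-\rho_Z\geq-\eta'\log|s_Z|^2-C$. Since $M\eta'\geq1$, we get $G(x)\leq C$. Hence $S\leq C|s_Z|^{-C}$ everywhere. Step 1 and \eqref{data} also give $g^n\geq C^{-1}|s_Z|^C\omega_0^n$. Thus
\begin{equation}\label{two}
S+S'\leq C|s_Z|^{-C}.
\end{equation}

\emph{Step 3: limits.} On compact subsets of $W\setminus Z$, all derivatives of $\lambda$ and $F$ are uniformly bounded, and so are $\varphi$, $S$ and $S'$. The interior $C^{2,\alpha}$ estimate for solutions with bounded Laplacian \cite{TWWY} and Schauder theory bound all derivatives of $\varphi$ there.

Fix $\tau$ and let $\delta_i\to0$ for $D_i\subset E$. Then $\lambda\to0$ off $E$, and a subsequence of the solutions converges to a function $\varphi_\tau$. It is bounded above, so it extends to a $\theta$-psh function on $W$. Step 1 gives (1). The estimates for $Z=E$ give (2), and those for $Z=D$ give (3).
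\end{proof}

The hypothesis $E\subset\Bp(L)$ enters through the next two lemmas.

\begin{lemma}\label{mass}
For every $\tau\in[0,1]$,
\[
\int_{W\setminus D}g_\tau^n\leq\vol(L)=\int_{W\setminus D}\omega_0\wedge g_\tau^{n-1}.
\]
\end{lemma}

\begin{proof}
The inequality follows from (P2). The function $\varphi_\tau$ is less singular than every barrier, so by (P2) the last integral equals $\langle L^{n-1}\rangle\cdot A_0$. By (P3) and \eqref{hyp}, this is $\langle L^{n-1}\rangle\cdot L=\vol(L)$.
\end{proof}

\begin{lemma}\label{stokes}
Fix $\tau>0$ and put $g=g_\tau$. Let $v$ be smooth on $W\setminus E$ with $0\leq v\leq C(1-\log|s_E|)$. Suppose that $\Delta_gv\geq f_1-f_2$, where $f_1,f_2\geq0$ are continuous and $\int f_2g^n<\infty$. Then $\int f_1g^n\leq\int f_2g^n$.
\end{lemma}

\begin{proof}
All integrals are over $W\setminus E$ with respect to $g^n$. For small $\eta>0$ the function $(1-\eta)\rho$ is a barrier. So for a suitable constant $C$, the function $h=\varphi_\tau-\rho+C$ is an exhaustion of $W\setminus E$ with $h\geq1$ and $v\leq Ch$. As $dd^ch=g-\omega_0$, Lemma \ref{mass} shows that $\Delta_gh$ is integrable and $\int\Delta_gh\leq0$.

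Let $\xi$ be smooth, convex and nonincreasing on $[0,\infty)$, with $\xi(0)=1$ and $\xi=0$ on $[1,\infty)$. For $T>0$, integration by parts gives
\[
\int\xi(h/T)\Delta_gv=\int\frac vT\,\xi'(h/T)\Delta_gh+\int\frac v{T^2}\,\xi''(h/T)|\partial h|_g^2 .
\]
We have $v\leq CT$ on the supports of these integrands. As $T\to\infty$, the first term on the right tends to zero by dominated convergence. The second is at most
\[
\frac CT\int\xi''(h/T)|\partial h|^2_g=-C\int\xi'(h/T)\Delta_gh,
\]
which tends to $C|\xi'(0)|\int\Delta_gh\leq0$. Since $\xi(h/T)$ increases to $1$, the lemma follows.
\end{proof}

\subsection{The estimate on a smooth variety}

\begin{proposition}\label{smooth}
In the setting of \S\ref{setting}, suppose that $H=K_W+\sum b_iD_i$ is nef and that $L=N+H+A$, where $A$ is ample and $N+\dv\alpha\geq0$ for a rational $q$-form $\alpha\neq0$. Then $\sigma_P(L)\leq w_N(P)$ for every prime divisor $P\subset W$.
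\end{proposition}

\begin{proof}
We first choose the data. Let $\omega_A\in c_1(A)$ be K\"ahler. Metrics on the components of $N$ define a function $\log|s_N|^2$ with $dd^c\log|s_N|^2=[N]-\Theta_N$. Since $H$ is nef, we can choose $dV$ so that
\[
\Theta_H:=-\Ric(dV)+\sum b_i\Theta_i\geq-\tfrac14\omega_A .
\]
Put $\theta=\Theta_N+\Theta_H+\omega_A$, and choose $t\in(0,1]$ with $t\theta\geq-\frac14\omega_A$. Let $\varphi_\tau$ and $g_\tau$ be given by Proposition \ref{ma}, and set
\[
\psi_\tau=\log|\alpha|^2_{g_\tau}+\log|s_N|^2 .
\]
Locally $\psi_\tau$ is the sum of $\log|\alpha_0|^2_{g_\tau}$ for a holomorphic form $\alpha_0$, a potential of the effective divisor $N+\dv\alpha$, and a smooth function. So where $g_\tau$ is defined, $e^{\psi_\tau}$ is continuous, $\psi_\tau$ is smooth wherever it is finite, and
\begin{equation}\label{psi}
\psi_\tau\leq q\log\tr_{g_\tau}\omega_0+C .
\end{equation}

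\emph{Step 1: the Bochner inequality.} Let $\tau>0$, write $g=g_\tau$, and put
\[
e_\tau=\sum_{D_i\not\subset E}\frac\tau{|s_i|^2+\tau}.
\]
In this step constants are independent of $\tau$. The equation, \eqref{log} and \eqref{hyp} give, off $E$,
\[
\Ric(g)\geq-tg+t\theta-\Theta_H-Ce_\tau\omega_0\geq-\gamma,
\]
where $\gamma=g+\Theta_H+\frac14\omega_A+Ce_\tau\omega_0\geq0$. The mean curvature of $\Omega^q$ for a K\"ahler metric has as eigenvalues the negatives of sums of $q$ distinct Ricci eigenvalues. The Bochner formula therefore gives $\Delta_g\log|\alpha_0|_g^2\geq-\tr_g\gamma$ where $\alpha_0\neq0$. Since $\Delta_g\varphi_\tau=n-\tr_g\theta$, we obtain
\[
\Delta_g(\psi_\tau-\varphi_\tau)\geq\tfrac34\tr_g\omega_A-2n-Ce_\tau\tr_g\omega_0
\]
wherever $\psi_\tau$ is finite.

By \eqref{cone}, choose $\eta>0$ such that $\omega'=\frac12\omega_A+\eta\,dd^c\kappa_\tau$ is positive and $(\omega')^n\geq c\mu_\tau$. Put
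\[
u_\tau=\psi_\tau-\varphi_\tau+\eta\kappa_\tau,\qquad J=\tfrac14\tr_g\omega_A+\tr_g\omega' .
\]
Then $\Delta_gu_\tau\geq J-2n-Ce_\tau\tr_g\omega_0$.

Consider a point where $J\leq2n+1$. There $\psi_\tau\leq C$ by \eqref{psi}. Also $c\mu_\tau\leq(\omega')^n\leq Cg^n=Ce^{t\varphi_\tau}\mu_\tau$, so $\varphi_\tau\geq-C$. Hence $u_\tau\leq C_0$ at such a point, for a constant $C_0$. We conclude that
\begin{equation}\label{boch}
\Delta_gu_\tau\geq1-Ce_\tau\tr_g\omega_0\qquad\text{on }\{u_\tau>C_0\}.
\end{equation}

\emph{Step 2: $u_0\leq C_0$.} Let $\Phi$ be smooth and convex, zero on $(-\infty,C_0]$, with $0<\Phi'\leq1$ on $(C_0,\infty)$. For $\tau>0$ the function $v=\Phi(u_\tau)$ is smooth on $W\setminus E$. It has at most logarithmic growth along $E$, by \eqref{psi} and Proposition \ref{ma}(1),(2). Lemma \ref{stokes} and \eqref{boch} give
\begin{equation}\label{int}
\int\Phi'(u_\tau)\,g_\tau^n\leq C\int e_\tau\,\omega_0\wedge g_\tau^{n-1},
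\end{equation}
with $C$ independent of $\tau$.

Let $\tau\to0$ along the sequence of Proposition \ref{ma}(3). The forms $\omega_0\wedge g_\tau^{n-1}$ converge pointwise off $D$, and by Lemma \ref{mass} they have the same mass as their limit. So they converge in $L^1$. The $e_\tau$ are uniformly bounded and tend to zero off $D$, so the right side of \eqref{int} tends to zero. By Fatou's lemma $\Phi'(u_0)=0$ off $D$. Thus
\begin{equation}\label{lower}
\varphi_0\geq\psi_0-C\qquad\text{on }W\setminus D .
\end{equation}

\emph{Step 3: Lelong numbers.} Take a small coordinate polydisc $(z,y)$ at a general point of $P=\{z=0\}$, meeting no other component of $D$ or $N$. Let $\omega_c$ be the cylindrical metric $|dz/z|^2+|dy|^2$. By the definition of $w_N$, after shrinking,
\[
\log|\alpha|^2_{\omega_c}+\log|s_N|^2=w_N(P)\log|z|^2+O(1).
\]
Write $g_0=dd^c\phi$ with $\phi\leq0$ psh. The mean of $\phi$ over the product of $\{|z|=r\}$ with a fixed polydisc in $y$ is finite and convex in $\log r$. So it is at least $C\log r$ for small $r$.

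The regions $\{r<|z|<2r\}$ all have the same size for $\omega_c$. Testing $\Delta_{\omega_c}\phi\geq0$ against a cutoff function shows that the mean of $\tr_{\omega_c}g_0$ on such a region is at most $C|\log r|$. So the region contains a point $x_r$ at which $g_0\leq C|\log r|\,\omega_c$. By \eqref{lower},
\[
\varphi_0(x_r)\geq w_N(P)\log r^2-q\log|\log r|-C .
\]
If $\nu$ is the generic Lelong number of $\varphi_0$ along $P$, then $\varphi_0\leq\nu\log|z|^2+C$. Letting $r\to0$ gives $\nu\leq w_N(P)$, and (P1) finishes the proof.
\end{proof}

\subsection{The estimate for klt pairs}

\begin{theorem}\label{key}
Let $Y\to X$ be projective and birational, with $X$ normal and affine. Let $(Y,\Delta)$ be $\Q$-factorial and klt, with $H=K_Y+\Delta$ nef over $X$. Let $\alpha\neq0$ be a rational $q$-form and $N$ a $\Q$-divisor with $N+\dv\alpha\geq0$. Then $\sigma_P(N+H)\leq w_N(P)$ for every prime divisor $P$ over $Y$.
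\end{theorem}

\begin{proof}
\emph{Step 1: compactification.} Let $\bar X$ be the normalized projective closure of $X$, and extend $Y\to X$ to a morphism $Y'\to\bar X$ of normal projective varieties. On a log resolution, take as boundary the strict transform of $\Delta$ together with all exceptional divisors, the latter with a coefficient slightly below $1$. Run the MMP over $Y'$ \cite{BCHM}. The result is small over the $\Q$-factorial variety $Y$, hence isomorphic to it there. Then run the MMP over $\bar X$. This changes nothing over $X$, because $H$ is nef over $X$.

We obtain a $\Q$-factorial klt compactification $(\bar Y,\bar\Delta)$ whose log canonical divisor is semiample over $\bar X$. Add to $\bar\Delta$ a general $\Q$-divisor equivalent to the pullback of $\cO_{\bar X}(m)$, with $m\gg0$. The pair stays klt, the divisor $\bar H=K_{\bar Y}+\bar\Delta$ is nef, and $\bar H|_Y\sim_\Q H$. Extend $N$ to $\bar N$ by adding a large multiple of the pullback of the hyperplane at infinity. Then $\bar N+\dv\alpha\geq0$ and $\bar N+\bar H$ is big.

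\emph{Step 2: reduction to Proposition \ref{smooth}.} Let $\bar A$ be an ample $\Q$-divisor and $\bar L=\bar N+\bar H+\bar A$. Choose a small rational $\eta>0$ and a divisible $m$ such that $|m(\bar L-\eta\bar A)|$ has base locus $\Bp(\bar L)$. Let $p\colon W\to\bar Y$ be a log resolution of this system and of $\bar\Delta$, on which $P$ appears. Write
\[
p^*(\bar L-\eta\bar A)\sim_\Q M+F_1,
\]
with $M$ semiample and $F_1\geq0$ having support $p^{-1}\Bp(\bar L)$.

Since $\bar Y$ is $\Q$-factorial, there is an arbitrarily small $F_0\geq0$ with support $\Ex(p)$ such that $A=p^*\bar A-F_0$ is ample. Choose an exceptional $F_2\geq0$ such that $N_W=p^*\bar N+F_0+F_2$ satisfies $N_W+\dv\alpha\geq0$. Then
\[
L:=N_W+p^*\bar H+A=p^*\bar L+F_2\sim_\Q(M+\eta A)+(\eta F_0+F_1+F_2).
\]
The support $E$ of the last term is $p^{-1}\Bp(\bar L)\cup\Ex(p)$, which equals $\Bp(p^*\bar L)$ by \cite[Proposition 2.3]{BBP}. Every effective divisor equivalent to $L$ contains $F_2$, so $E\subset\Bp(L)$ as well. Write $p^*\bar H=K_W+\sum b_iD_i$. Then $b_i<1$, and $b_i\geq0$ unless $D_i$ is exceptional. So \eqref{hyp} holds.

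Proposition \ref{smooth} now gives
\[
\sigma_P(\bar L)+\ord_PF_2=\sigma_P(L)\leq w_N(P)+\ord_P(F_0+F_2).
\]
Letting $F_0\to0$, we get $\sigma_P(\bar L)\leq w_N(P)$.

\emph{Step 3: removing the ample divisor.} Apply Step 2 to $\bar A/k$ and restrict to $Y$. By subadditivity,
\[
\sigma_P(N+H)\leq w_N(P)+\tfrac1k\,\sigma_P(-\bar A|_Y).
\]
The number $\sigma_P(-\bar A|_Y)$ is finite, and we let $k\to\infty$.
\end{proof}

\section{Vanishing theorem}

\subsection{Running the MMP}
In this subsection and the next, $Y$ is $\Q$-factorial and klt, and is projective and birational over a normal affine variety $X$. We fix an lc pair $(\G,B)$ on $Y$, with $\G$ defined by $\alpha$, and put
\[
N=B-\dv\alpha,\qquad Q=K_\G+B=K_Y+N .
\]

\begin{lemma}\label{half}
Let $(Y,\Delta)$ be klt with $H=K_Y+\Delta$ nef over $X$. Then there is a klt pair $(Y,\Delta')$ with $K_Y+\Delta'\sim_\Q H+\frac12Q$.
\end{lemma}

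\begin{proof}
By Theorem \ref{key} and \eqref{disc}, $\sigma_P(N+H)\leq A_Y(P)$ for all $P$. For divisible $m$, let $\mathfrak b_m$ be the base ideal of $|m(N+H)|$. The valuative formula for the log canonical threshold of a graded sequence (\cite[Corollary 2.16]{JM}, and \cite[Lemma 1.7]{BJ} on klt varieties) gives
\[
\lim_m\,m\lct(Y,\mathfrak b_m)=\inf_P\frac{A_Y(P)}{\sigma_P(N+H)}\geq1 .
\]
So for each $c'\in(0,1)$ there is $0\leq\Gamma\sim_\Q N+H$ with $(Y,c'\Gamma)$ klt.

Choose $c>1$ with $(Y,c\Delta)$ klt, and then $c'$ with $\frac1{2c}+\frac1{2c'}\leq1$. The boundary $\Delta'=\frac12(\Delta+\Gamma)$ is klt, and
\[
K_Y+\Delta'\sim_\Q\tfrac12H+\tfrac12(K_Y+N+H)=H+\tfrac12Q.\qedhere
\]
\end{proof}

The coefficient $\frac12$ does not depend on $\Delta$, so the lemma can be iterated. By a \emph{classical step} we mean a $Q$-negative divisorial contraction or flip over $X$ that is also a step of the MMP of some klt pair. Such a step keeps the variety $\Q$-factorial and klt. By the negativity lemma it does not decrease the discrepancies of $(\G,B)$, so this pair stays lc, or klt if it was klt.

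\begin{proposition}\label{mmp}
Let $(Y,\Delta)$ be klt with $H=K_Y+\Delta$ nef over $X$. For every integer $j\geq0$ there is a finite sequence of classical steps $Y\dashrightarrow Y'$ after which the transform of $H+\frac j2Q$ is nef over $X$ and $\Q$-linearly equivalent to the log canonical divisor of a klt pair.
\end{proposition}

\begin{proof}
By induction it suffices to treat $j=1$. Take $\Delta'$ from Lemma \ref{half} and put $\Delta_s=(1-s)\Delta+s\Delta'$. Choose $0\leq C\sim_\Q-\frac12Q$, and an integer $k>0$ such that $(Y,\Delta_s+\frac1kC)$ is klt for all $s\in[0,1]$. We have
\[
K_Y+\Delta_{(i+1)/k}+\tfrac1kC\sim_\Q K_Y+\Delta_{i/k}.
\]
Run the $(K_Y+\Delta_{1/k})$-MMP over $X$ with scaling of $\frac1kC$. Every divisor is big over $X$, so it ends with a minimal model \cite[Corollary 1.4.2]{BCHM}.

Each contracted ray is $C$-positive, hence $Q$-negative. It is therefore $(K_Y+\Delta_s)$-negative for all $s\geq1/k$. So the boundaries $\Delta_{i/k}+\frac1kC$ with $i\geq2$ remain klt, and we can continue with $\Delta_{2/k},\dots,\Delta_1$.
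\end{proof}

\subsection{Vanishing for extremal contractions}

\begin{proposition}\label{step}
Suppose that $(\G,B)$ is klt, and let $L$ be a Weil divisor on $Y$ with $L\equiv_XQ$. Let $\phi\colon Y\to Z$ be the contraction of a classical step, and put $L_Z=\phi_*L$. Then
\[
R\phi_*\cO_Y(L)=\cO_Z(L_Z).
\]
If $\phi$ is small, the same holds for the transform $L^+$ on the flip $\phi^+\colon Y^+\to Z$.
\end{proposition}

\begin{proof}
If $\phi$ is small, then clearly $\phi_*\cO_Y(L)=\cO_Z(L_Z)$. If $\phi$ is divisorial, this holds because $L-\phi^*L_Z$ is effective and exceptional.

For the higher direct images we use the Kawamata--Viehweg theorem \cite[Theorem 1-2-5, Remark 1-2-6]{KMM}. For a projective birational morphism, it gives vanishing for a $\Q$-Cartier Weil divisor $L$ whenever $L-(K+\Gamma)$ is relatively nef for some klt boundary $\Gamma$.

Adding a general ample divisor to the boundary defining the step, we find a klt pair $(Y,\Delta)$ with $K_Y+\Delta\sim_{\Q,Z}0$. In the small case its transform on $Y^+$ has the same properties, and $L^+$ is $\phi^+$-ample. This proves the assertion on $Y^+$.

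On $Y$ it suffices to find a klt boundary $\Gamma\sim_{\Q,Z}N$, since then $L\equiv_ZK_Y+\Gamma$. Add to $\Delta$ a small multiple of an effective divisor equivalent to $N$, and apply \cite{BCHM}. We get an $N$-MMP $Y\dashrightarrow Y'$ over $Z$, with $Y'$ $\Q$-factorial and klt and the transform $N'$ semiample over $Z$. On a common log resolution $p\colon W\to Y$, $p'\colon W\to Y'$, write
\[
p^*N=p'^*N'+F,\qquad F\geq0 .
\]
For a prime divisor $P\subset W$ we have $\ord_PF=w_N(P)-w_{N'}(P)$. We claim that
\[
\ord_PF<A_Y(P).
\]
If $P$ is invariant, then $w_N(P)\leq A_Y(P)$ by \eqref{disc}, and $w_{N'}(P)>0$ by Lemma \ref{ext}. If $P$ is not invariant, then $w_N(P)<A_Y(P)$ because $(\G,B)$ is klt, and $w_{N'}(P)\geq0$ by Lemma \ref{ext}. This proves the claim.

Let $M\sim_{\Q,Z}p'^*N'$ be a general effective divisor with small coefficients, and put $\Gamma=p_*(M+F)$. Then $\Gamma\sim_{\Q,Z}N$ and $p^*\Gamma=M+F$. By the claim, $(Y,\Gamma)$ is klt.
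\end{proof}

\subsection{Vanishing for birational morphisms}

\begin{theorem}\label{main}
Let $f\colon Y\to X$ be a projective birational morphism of normal varieties, with $Y$ of klt type. Let $\G$ be a distribution on $Y$ and $(\G,B)$ a klt pair. Let $L$ and $L_X$ be $\Q$-Cartier Weil divisors on $Y$ and $X$ such that $L\equiv_XK_\G+B$ and $L-f^*L_X$ is effective and exceptional. Then for every log resolution $\pi\colon W\to X$,
\[
Rf_*\cO_Y(L)\simeq R\pi_*\cO_W(\rd{\pi^*L_X}).
\]
If $X$ is of klt type, then $Rf_*\cO_Y(L)=\cO_X(L_X)$.
\end{theorem}

\begin{proof}
By Lemma \ref{rat}, the right side does not depend on $W$, and equals $\cO_X(L_X)$ when $X$ is of klt type. So we may assume that $\pi$ factors through $p\colon W\to Y$. The same lemma gives $Rp_*\cO_W(\rd{p^*L})=\cO_Y(L)$. It remains to show that the inclusion
\begin{equation}\label{incl}
\cO_W(\rd{\pi^*L_X})\subset\cO_W(\rd{p^*L})
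\end{equation}
becomes an isomorphism under $R\pi_*$.

This assertion is local on $X$. It is unaffected by passing to a higher resolution $W$, or to a small $\Q$-factorialization of $Y$. So assume that $X$ is affine and that $Y$ is $\Q$-factorial and klt.

Put $E=L-f^*L_X$, so that $E\equiv_XQ=K_\G+B$. Choose a klt pair $(Y,\Delta)$ with $H=K_Y+\Delta$ ample over $X$, and a divisor $0\leq G\sim_\Q-H$. Take $j$ so large that $\frac j2\ord_PE>\ord_PG$ for every component $P$ of $E$. Proposition \ref{mmp} gives classical steps
\[
Y=Y_0\dashrightarrow Y_1\dashrightarrow\dots\dashrightarrow Y_k
\]
such that $\frac j2E_k-G_k$ is nef over $X$, where subscripts denote transforms. The negativity lemma gives $G_k-\frac j2E_k\geq0$. By the choice of $j$ we get $E_k=0$, so $L_k$ is the pullback of $L_X$.

We may assume that $W$ has morphisms $p_i$ to all the $Y_i$. As the steps are $L$-negative,
\[
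p^*L=p_0^*L_0\geq p_1^*L_1\geq\dots\geq p_k^*L_k=\pi^*L_X .
\]
Let $Z_i$ be the base of the step $Y_i\dashrightarrow Y_{i+1}$. By Lemma \ref{rat} and Proposition \ref{step}, both sheaves in
\[
\cO_W(\rd{p_{i+1}^*L_{i+1}})\subset\cO_W(\rd{p_i^*L_i})
\]
have direct image $\cO_{Z_i}(L_{Z_i})$ on $Z_i$, and no higher direct images there. So this inclusion becomes an isomorphism under $R\pi_*$. Their composite is \eqref{incl}.
\end{proof}

\section{Applications}

Throughout this section $f\colon(Y,\G)\to(X,\F)$ is a projective birational morphism of normal varieties, and $\G$ is the foliation, or distribution, induced by $\F$.

\begin{corollary}[Grauert--Riemenschneider vanishing]\label{gr}
If $\F$ and $\G$ are canonical and $X$ and $Y$ are of klt type, then $Rf_*\cO_Y(K_\G)=\cO_X(K_\F)$.
\end{corollary}

\begin{proof}
The pair $(\G,0)$ is klt, and $K_\G-f^*K_\F$ is effective and exceptional. Apply Theorem \ref{main} with $L=K_\G$ and $L_X=K_\F$.
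\end{proof}

\begin{corollary}[Arbitrary base]\label{formula}
Suppose that $\F$ and $\G$ are canonical and $Y$ is of klt type. For a log resolution $\pi\colon W\to X$ we have $Rf_*\cO_Y(K_\G)\simeq R\pi_*\cO_W(\rd{\pi^*K_\F})$. If $K_\F$ is Cartier, then
\[
R^if_*\cO_Y(K_\G)\simeq\cO_X(K_\F)\otimes R^i\pi_*\cO_W ,
\]
and these sheaves vanish for all $i>0$ if and only if $X$ has rational singularities.
\end{corollary}

\begin{proof}
Apply Theorem \ref{main} as before, and then the projection formula.
\end{proof}

\begin{corollary}[Invariance of cohomology]\label{dual}
In the situation of Corollary \ref{gr},
\[
Rf_*\cO_Y(K_Y-K_\G)\simeq\cO_X(K_X-K_\F).
\]
Consequently $H^i(Y,K_\G)\simeq H^i(X,K_\F)$ and $H^i(Y,K_Y-K_\G)\simeq H^i(X,K_X-K_\F)$ for all $i$.
\end{corollary}

\begin{proof}
The sheaves $\cO_Y(K_\G)$ and $\cO_X(K_\F)$ are Cohen--Macaulay, being direct summands of the structure sheaves of the covers in Lemma \ref{rat}. Up to the same shift, their Grothendieck duals are therefore $\cO_Y(K_Y-K_\G)$ and $\cO_X(K_X-K_\F)$. Now dualize Corollary \ref{gr}.
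\end{proof}

We end with two examples showing that Corollary \ref{gr} needs hypotheses on both the base and the foliations.

\begin{example}\label{ex1}
Let $S$ be a normal surface with a non-rational singularity, $\tilde S\to S$ a resolution, and $C$ a smooth curve. Foliate $X=S\times C$ and $Y=\tilde S\times C$ by the copies of $C$. Then $\G$ is regular, $K_\F$ is Cartier and $K_\G=f^*K_\F$, so both foliations are canonical. By Corollary \ref{formula}, $R^1f_*\cO_Y(K_\G)\neq0$.
\end{example}

\begin{example}\label{ex2}
Let $X=\mathbb A^3$ and let $\F$ be defined by $\alpha=d\log(x/y)$. Let $Y$ be obtained by blowing up the line $\{x=z=0\}$ and then the strict transform of $\{x=y=0\}$.

Both varieties are smooth and toric. On either of them, $N=-\dv\alpha$ is at most the toric boundary $\Sigma$. So for every $P$,
\[
w_N(P)\leq\ord_P^{\log}(\alpha\wedge d\log y\wedge d\log z)+\ord_P\Sigma=A(P).
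\]
By \eqref{disc}, both $\F$ and $\G$ are lc.

We have $K_\G\sim-D_1-D_2$, where $D_1$ is the strict transform of $\{z=0\}$ and $D_2$ is the second exceptional divisor. These divisors are disjoint, but their images both contain the origin. So the function equal to $0$ on $D_1$ and to $1$ on $D_2$ does not extend to $Y$. Hence $H^1(Y,\cO_Y(-D_1-D_2))\neq0$, that is, $R^1f_*\cO_Y(K_\G)\neq0$.
\end{example}

\end{document}
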